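\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Ot}{\tilde{O}}
\newcommand{\defn}[1]{\textbf{\emph{#1}}}
\newcommand{\Solve}{\mathsf{Solve}}
\newcommand{\Prep}{\mathsf{Prep}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\bw}{\bar{w}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title{Nearly Work-Efficient Digraph Reachability with Span $n^{2/27+\epsilon}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fineman showed that single-source reachability in a digraph with $n$ vertices and $m$ arcs can be solved with $\Ot(m)$ work and $\Ot(n^{2/3})$ span. Jambulapati, Liu, and Sidford lowered the span to $n^{1/2+o(1)}$, which is still the best published bound for sparse graphs.

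This paper gives a randomized algorithm with $\Ot(m)$ work and $O((n^2/m)^{2/27}n^{\epsilon})$ span, for any constant $\epsilon>0$. In particular, span $O(n^{0.075})$ suffices on every digraph. The algorithm also finds the strongly connected components and sorts them topologically. It adds no shortcuts, and its span is well below the $n^{2/9-o(1)}$ lower bound for breadth-first search on a shortcutted graph.

The main tool is a partition of any acyclic graph into about $s$ layers such that a search from any sources needs recursive calls on only about a $1/s$ fraction of the graph. This saves work at the expense of span. The saved work pays for searches from random vertices, which shrink the problem without spending span.
\end{abstract}

\section{Introduction}

A sequential graph search takes linear time. This paper asks how much of a directed search can be done in parallel if the total number of operations must remain nearly linear.

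The \defn{work} of a parallel algorithm is its number of operations, and its \defn{span} is the length of its longest chain of dependent operations. The notation $\Ot$ hides powers of $\log n$. A search algorithm is \defn{nearly work efficient} if its work is $\Ot(m)$.

\paragraph{Problem and history.}
In single-source reachability, the input is a simple digraph and a source vertex, and the output is the set of vertices that the source can reach. The graph has $n$ vertices and at most $m$ arcs, where $n\le m\le n^2$.

Breadth-first search (BFS) has linear work but may have linear span. Transitive closure has polylogarithmic span but needs the work of matrix multiplication. Ullman and Yannakakis~\cite{UY} and Spencer~\cite{Spencer} gave tradeoffs between these extremes, and Kogan and Parter~\cite{KP26} recently revisited the polylogarithmic end.

Fineman~\cite{Fineman} gave the first nearly work-efficient algorithm with polynomially sublinear span, namely $\Ot(n^{2/3})$. Jambulapati, Liu, and Sidford~\cite{JLS} improved this to $n^{1/2+o(1)}$. Ashvinkumar, Bernstein, Probst Gutenberg, and Saranurak~\cite{ABPS} went below $\sqrt n$ on graphs that are not sparse. Table~\ref{tab} lists these bounds.

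\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|c|c|}\hline
 & Span & Span for $m=\Theta(n)$\\ \hline\hline
Parallel BFS & $\Ot(n)$ & $\Ot(n)$\\ \hline
Fineman~\cite{Fineman} & $\Ot(n^{2/3})$ & $\Ot(n^{2/3})$\\ \hline
Jambulapati et al.~\cite{JLS} & $n^{1/2+o(1)}$ & $n^{1/2+o(1)}$\\ \hline
Ashvinkumar et al.~\cite{ABPS} & $(n^{\omega+o(1)}/m)^{1/(2\omega-2)}$ & $n^{1/2+o(1)}$\\ \hline
This paper & $O((n^2/m)^{2/27}n^\epsilon)$ & $O(n^{2/27+\epsilon})$\\ \hline
\end{tabular}
\caption{Reachability with $\Ot(m)$ work. Here $\omega$ is the exponent of matrix multiplication. All algorithms but BFS are randomized.}\label{tab}
\end{table}

\subsection{Approach and Contributions}

The algorithms of~\cite{Fineman,JLS,ABPS} add arcs of the transitive closure, called shortcuts, and then run BFS. That approach has limits. With $\Ot(n)$ shortcuts one can reach diameter $\Ot(n^{1/3})$~\cite{KP22}, though not by any known nearly linear construction. Following Hesse~\cite{Hesse}, Hoppenworth, Xu, and Xu~\cite{HXX} gave graphs whose diameter remains $n^{2/9-o(1)}$ after any $\Ot(m)$ shortcuts are added. A polynomial lower bound holds even if new vertices are allowed~\cite{BFHHS}. The algorithm here avoids these bounds by choosing its subproblems according to what the source has reached.

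\begin{theorem}\label{thm:main}
For every constant $\epsilon>0$ there is a randomized parallel algorithm that, with high probability, solves single-source reachability with $\Ot(m)$ work and $O((n^2/m)^{2/27}n^\epsilon)$ span. Within the same bounds it outputs the strongly connected components in topological order.
\end{theorem}

The power of $\log n$ in the work depends on $\epsilon$. No fast matrix multiplication is used. The proof has the following parts, of which the first three concern acyclic graphs (DAGs).
\begin{itemize}
\item (Section~\ref{sec:cut}.) A partition of a DAG in which every search can skip most of the parts.
\item (Section~\ref{sec:red}.) A family of reductions to smaller DAGs, one for each exchange rate between work and span.
\item (Sections~\ref{sec:bal} and~\ref{sec:lin}.) A rule for choosing among these reductions, and the removal of the last $n^\epsilon$ factor from the work.
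\item (Section~\ref{sec:gen}.) A reduction from general digraphs to DAGs with a known topological order.
\end{itemize}

\subsection{Algorithm and Analysis Overview}

The algorithm has two basic moves.

The first is to \emph{cut} the DAG into about $s$ layers, each a union of independent cells, and to process the layers in order. Some cells are known to reach all of some later cells. Once the search touches the earlier cell, the later one can be marked without being searched. The cut is chosen so that the cells actually searched carry about a $1/s$ fraction of the arcs, whatever the sources are. This move multiplies the span by $s$ and divides the recursive work by $s$.

The second is to search in advance from $K$ random \emph{hubs}. When the sources arrive, we can see at once which hubs they reach. Descendants of reached hubs are reached, and ancestors of unreached hubs are not. In a DAG with $x$ vertices, at most about $x/K$ vertices lie between any two undecided ones. This move costs $K$ searches, but all cells of a cut can make them at the same time, before the real search begins.

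\paragraph{Combining the moves.}
A further saving comes from laying a cut over the undecided set. The cells that this set covers only in part contribute about a $1/s$ fraction of the arcs, so they can be solved from scratch. The cells that it covers completely can be preprocessed ahead of time. A path may alternate between the two kinds many times, so the recursion must accept inputs that are already partly solved. Most of the notation in Section~\ref{sec:red} serves this purpose. The exponent is
\[
\max_{0<\beta,g<1}\ \frac{\beta(1-\beta)\,g(1-g)}{\beta+g}=\frac{2}{27},
\]
where $\beta$ is the exchange rate between work and span and $s=K^g$.

\paragraph{Ideas from earlier work.}
Partitioning by reachability to and from random vertices is the basis of~\cite{Fineman,JLS}, and sampling at geometric rates to compare the sizes of reachable sets goes back to Cohen~\cite{Cohen}. The two pruning rules for hubs are familiar from reachability indices; see, e.g.,~\cite{HHS}. The cut is analogous to geometric partitions of low crossing number~\cite{Matousek}. Chain covers were used for shortcutting in~\cite{KP22}. The potential in Section~\ref{sec:bal} is modeled on Blackwell's approachability argument~\cite{Blackwell}. Reducing to DAGs by a low-diameter decomposition follows Haeupler, Jiang, and Saranurak~\cite{HJS25,HJS26}. The version in Section~\ref{sec:gen} combines the partition of Calinescu, Karloff, and Rabani~\cite{CKR} with Fineman's asymmetry argument and decreasing search radii.

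\section{Preliminaries}\label{sec:pre}

An \defn{elementary step} is a standard parallel primitive: a parallel loop with a constant-size body, sorting, prefix sums, or undirected connected components. Each has nearly linear work and $\Ot(1)$ span~\cite{JaJa}.

The letter $n$ always refers to the original input and is assumed to be large enough. An event holds \defn{with high probability} if it fails with probability at most $n^{-c}$, for a constant $c$ of our choice. Only polynomially many such events are used, and executions are analyzed up to the first failure.

Until Section~\ref{sec:gen}, the graph is a DAG with at most $n$ vertices, numbered in topological order. Write $u\preceq v$, and say that $u$ \defn{precedes} $v$, if there is a possibly empty path from $u$ to $v$. The descendants and ancestors of a set $S$, including $S$, are $R^+(S)$ and $R^-(S)$. A \defn{chain} is a set totally ordered by $\preceq$. The \defn{interval} $[u,v]$ is $\{y:u\preceq y\preceq v\}$. A set $U$ is \defn{convex} if it contains $[u,v]$ whenever $u,v\in U$. Let $d^-_U(v)$ and $d^+_U(v)$ count the ancestors and descendants of $v$ in $U$.

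A \defn{query} on a convex set $U$ specifies sources $S\subseteq U$ and asks for $R^+(S)\cap U$ or for $R^-(S)\cap U$. The two directions are symmetric, so only forward queries are described. A query on a convex subset of $U$ can be answered by a query on $U$.

\paragraph{Layerings.}
A \defn{layering} of a convex set $U$ with \defn{height} $h$ is a map $U\to\{0,\dots,h-1\}$ that does not decrease along arcs. Its level sets are \defn{layers}, and their weakly connected components are \defn{cells}. Layers and cells are convex. Comparable vertices in one layer lie in one cell. Hence a chain meets at most $h$ cells, and queries on different cells of one layer can be merged into a single query.

A sum of layerings is a layering, and the heights add. Each summand is constant on each cell of the sum. If every cell of a layering of height $h$ receives its own layering of height $h'$, the lexicographic combination has height $hh'$.

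A \defn{sweep} answers a query on $U$ in $h$ stages, one per layer. In each stage it queries the cells of that layer in parallel. The sources of a cell are its members that lie in $S$ or have an arc from a vertex already reached.

\paragraph{Gauges.}
A \defn{gauge} $F$ is a multiset of chains with positive weights, and $F(W)$ is the total weight of the chains that meet $W$. It is a \defn{unit gauge} if all weights are $1$. Each vertex stores the names and weights of its chains; weights need only be kept to within a constant factor. For the cells $C$ of a layering of $U$ with height $h$,
\begin{equation}\label{eq:gauge}
\sum_C F(C)\le h\,F(U).
\end{equation}

\paragraph{Tools.}
A \defn{test family with threshold $x\ge1$} consists of $\Theta(\log n)$ independent random sets for each $i$ with $2x\le2^i<4n$. Each of these sets contains each vertex independently with probability $2^{-i}$.

\begin{lemma}\label{lem:sig}
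Let $U$ be a convex set that is independent of a test family with threshold $x$. From $O(\log^3n)$ queries on $U$, whose sources are subsets of test sets, one can compute a layering of height $O(\log^3n)$ such that, with high probability, every cell $C$ satisfies the following.
\begin{enumerate}
\item[(i)] Either $d_U^-(v)<x$ for all $v\in C$, or a known vertex $a\in U$ precedes all of $C$. Either $d_U^+(v)<x$ for all $v\in C$, or all of $C$ precedes a known vertex $b\in U$.
\item[(ii)] If $x=1$ and $u\preceq v$ lie in $C$, then $d_U^-(v)\le2d_U^-(u)$ and $d_U^+(u)\le2d_U^+(v)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a test set $A$, let $A_{j,e}$ consist of the members of $A\cap U$ whose number has $j$th bit $e$. The signature of $v$ lists the indicators of $v\in R^+(A_{j,e})$ and of $v\notin R^-(A_{j,e})$, over all $A,j,e$. No indicator decreases along an arc. Their sum is therefore a layering, and the signature is constant on each cell.

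Suppose $d=d^-_U(v)\ge x$, and take $i$ with $2d\le2^i<4d$. A given ancestor of $v$ in $U$ is the only such ancestor in a test set of rate $2^{-i}$ with probability at least $1/(8d)$. So with high probability some test set $A$ contains exactly one. This happens precisely when, for every $j$, exactly one of $A_{j,0}$ and $A_{j,1}$ reaches $v$. The signature then spells out that ancestor, which is consequently shared by the whole cell.

If $u\preceq v$ and $d>2d_U^-(u)$, a test set of the same rate has, within $U$, an ancestor of $v$ and none of $u$ with probability at least $1/16$. So with high probability $u$ and $v$ have different signatures. Descendants are symmetric.
\end{proof}

A layering of $U$ is \defn{padded} if every cell $C$ has known \defn{anchors} $a,b\in U$ with
\[
C\subseteq[a,b],\qquad d_U^-(b)\le2d_U^-(a),\qquad d_U^+(a)\le2d_U^+(b).
\]
For every $v\in C$ this implies
\begin{equation}\label{eq:pad}
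|C|\le d_U^-(b)\le2d_U^-(v)\qquad\text{and}\qquad|C|\le d_U^+(a)\le2d_U^+(v).
\end{equation}

\begin{lemma}\label{lem:pad}
With high probability, $\Ot(1)$ queries on $U$ yield a padded layering of height $\Ot(1)$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:sig} with $x=1$ to $U$, and then with fresh tests to each layer. Part~(i) of the second application supplies the anchors. They lie in one cell of the first application, so its part~(ii) gives the inequalities.
\end{proof}

\section{Cutting a DAG}\label{sec:cut}

A \defn{cut} of a convex set $U$ is a layering together with a strict partial order $\lhd$ on its non-singleton cells, such that $C\lhd C'$ implies that every vertex of $C$ precedes every vertex of $C'$. For nonnegative vertex weights $w$, the \defn{width} of the cut is the largest total weight of a $\lhd$-antichain.

A sweep along a cut does not query singleton cells or cells without sources. It also does not query $C'$ if some $C\lhd C'$ has a reached vertex, because then all of $C'$ is reached. Hence \emph{the queried cells form an antichain}. The same holds when the sweep is restricted to a convex subset of $U$.

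This section proves that cuts of small height and width can be found. Fix powers of two $2\le k\le Z\le n$, and let $\eta=\log k/\log Z$. Polylogarithmic factors in this section do not depend on $k$ or $Z$.

\begin{theorem}\label{thm:cut}
There is $L=\Ot(1)$ such that, for every $J\ge1$, one can compute with high probability a cut of $U$ with height at most $(Lk)^J$ and width at most $n^\eta(L/k)^Jw(U)$. This takes $\poly(J,Z,\log n)$ elementary steps and $\Ot(JZ)$ batches of queries. A batch has one query in each layer of some layering of $U$ of height at most $(Lk)^J$.
\end{theorem}

\subsection{A Single Step}

Call a cell $C$ \defn{large} if $|C|>\max\{1,|U|/Z\}$. A layering has fewer than $Z$ large cells. The cuts in this subsection relate only large cells, so their orders can be stored explicitly.

Such cuts can be added. Add the layerings, relate two large cells if the cells containing them are related in some summand, and take the transitive closure. An antichain of large cells in the sum is then contained in an antichain of large cells in each summand.

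\begin{lemma}\label{lem:step}
For any integer $1\le k'\le k$, one can compute a cut of height $\Ot(k')$ in which every antichain of large cells has weight $\Ot(w(U)/k')$. This takes $\Ot(Z)$ queries on $U$ and $\poly(Z,\log n)$ elementary steps.
\end{lemma}
\begin{proof}
Maintain a layering $\lambda$, initially zero, and run $\lfloor2\lg n\rfloor+1$ phases. Each phase does the following.
\begin{enumerate}
\item Refine each layer of $\lambda$ by a padded layering of that layer. For large cells, set $C\lhd C'$ if their anchors satisfy $b(C)\preceq a(C')$. This is the cut of the phase.
\item Repeat $k'$ times: choose a maximum-weight antichain $\mathcal A$ among the large cells not yet chosen, and add to $\lambda$ the indicator of $R=R^+(\{b(C):C\in\mathcal A\})$.
\end{enumerate}
The order takes one query per large cell, and each antichain is a minimum-cut computation on $O(Z)$ nodes. The height of $\lambda$ stays $O(k'\log n)$. By the greedy choice, every antichain of unchosen large cells has weight at most $w(U)/k'$.

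Suppose that $v$ lies in a chosen cell $C\in\mathcal A$ with anchors $a$ and $b$. Then $b\in R$. Also $a\notin R$, because $a\ne b$ and $\mathcal A$ is an antichain. Count ancestors and descendants of $v$ within its layer of $\lambda$. If $v\in R$, then $v$ is separated from all ancestors of $a$, which by padding are at least half of its own. If $v\notin R$, then $v$ is separated from all descendants of $b$, which are at least half of its own. So the product of the two counts is at least halved. This product never increases and lies in $[1,n^2]$. Therefore every vertex has a phase in which its cell is not chosen.

Output the sum of the cuts of all phases. Given an antichain of large cells in the sum, charge each of its vertices to a phase in which its cell was not chosen. Each phase is charged at most $w(U)/k'$.
\end{proof}

A similar bound is needed for gauges. It does not follow at once, since cutting a chain creates more cells that meet it.

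\begin{lemma}\label{lem:gstep}
Let $F$ be a gauge and $\lambda$ a layering of $U$ with height $\Ot(k)$. With the resources of Lemma~\ref{lem:step}, one can compute a cut of height $\Ot(k)$, with $\lambda$ constant on each cell, such that every antichain $\mathcal A$ of large cells satisfies
\[
\sum_{C\in\mathcal A}w(C)=\Ot(w(U)/k)\qquad\text{and}\qquad\sum_{C\in\mathcal A}F(C)=\Ot(F(U)).
\]
\end{lemma}
\begin{proof}
Let $\mu_0$ be $\lambda$ plus the cut of Lemma~\ref{lem:step} for $w$ and $k$. For $i=1,\dots,\lg k+1$, let $w_i(v)$ be the total weight of the chains whose first vertex in the $\mu_{i-1}$-cell of $v$ is $v$ itself. For $i\le\lg k$, let $\mu_i$ be the cut of Lemma~\ref{lem:step} for $w_i$ and $k/2^i$. Output $\sum_i\mu_i$.

By~\eqref{eq:gauge}, $w_i(U)=\Ot(k/2^i)F(U)$. So $\mathcal A$ has $w_i$-weight $\Ot(F(U))$ for every $i$, trivially so for the last one. Let $v$ be the first vertex of a chain in a cell $C$ of the sum. Then $v$ is also first in its cell of some $\mu_{i-1}$, since otherwise its predecessor on the chain would agree with it in every summand and lie in $C$. Hence $F(C)\le\sum_iw_i(C)$.
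\end{proof}

\subsection{Iterating the Step}

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
Apply Lemma~\ref{lem:step} with $k'=k$ to $U$, then to each non-singleton cell, and so on for $J$ levels. Combine the layerings lexicographically. Two bottom cells are ordered in the same way as the cells containing them at the level where they are first separated. Cells at one level are processed in lockstep, which gives the stated batches.

We show by induction on $J$ that the width is at most $|U|^\eta(L/k)^Jw(U)$. Fix an antichain of bottom cells and consider the top-level cells $C$ that contain its members. The large ones form an antichain, so they have total weight $\Ot(w(U)/k)$. The others are not singletons, so they satisfy $|C|^\eta\le(|U|/Z)^\eta=|U|^\eta/k$. Thus $\sum_C|C|^\eta w(C)\le(L/k)|U|^\eta w(U)$ for a suitable $L$, and the inductive hypothesis applies inside each $C$.
\end{proof}

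Small width also lets chains in different cells be joined end to end.

\begin{lemma}\label{lem:merge}
Take a cut from Theorem~\ref{thm:cut}, and suppose each non-singleton cell $C$ contains a multiset of at most $y\,w(C)$ chains. With $\poly(J,Z,\log n)$ elementary steps, these chains can be partitioned into groups whose number is at most $y$ times the width, where each group takes one chain from each of some cells $C_1\lhd C_2\lhd\cdots$. The union of a group is again a chain.
\end{lemma}
\begin{proof}
Dilworth's theorem~\cite{Dilworth} says that a finite partial order can be partitioned into as many totally ordered sets as the size of its largest antichain. Work up the hierarchy. In each cell, order the groups already formed in its children according to the order on those children, and merge them by such a partition. By induction, the number of groups equals the largest number of original chains in an antichain of bottom cells. Only the large children are related to anything, so each partition is an integral minimum-flow computation on $O(Z)$ nodes.
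\end{proof}

\section{Reducing to Smaller DAGs}\label{sec:red}

A \defn{procedure} is built by serial and parallel composition from elementary steps and \defn{calls}. A call is a query on a small convex set, to be answered by recursion. Each part of a procedure has a \defn{share} of the available time. The whole procedure has share $1$, parallel branches inherit their parent's share, and each of $t$ serial stages gets a $1/t$ fraction of it.

Fix polynomially bounded positive integer weights $w$ and a constant $\gamma>1$. A call on $W$ with share $\theta$ has \defn{cost} $w(W)\theta^{-\gamma}$. The cost of a procedure is the total cost of its calls. Thus parallel costs add, and $t$ stages cost $t^\gamma$ times the sum of their costs. Let $\|U\|$ be $w(U)$ plus the number of arcs inside $U$, and put
\[
\tau(\gamma)=\min\{2\gamma/27,\ \gamma-1,\ 1\}.
\]

\begin{theorem}\label{thm:red}
For all constants $\gamma>1$ and $0<\epsilon<1$ there is a constant $c\ge2$ with the following property. Let $Y=n^\delta$ for any constant $\delta>0$, and let $Y^2\le\nu\le n$. With high probability, a query on a convex set $U$ with $|U|\le\nu$ can be answered at cost at most $Y^{\tau(\gamma)+\epsilon}w(U)$, using calls on at most $\nu/Y$ vertices each. Every share is at least $Y^{-c}$, and the elementary steps have work at most $Y^c\|U\|$ and span at most $Y^c$.
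\end{theorem}

In this section $\rho=\gamma-1$, $\nu_0=\nu/Y$, $k=2^{\lceil\lg^{1/3}n\rceil}$, and $Z=2^{\lceil\lg^{2/3}n\rceil}$. Then $k$, $Z$, and $n^\eta$ are $n^{o(1)}$. So is $L^J$, whenever $L=\Ot(1)$ and $k^J\le\poly(n)$. Write $A\lesssim B$ for $A\le n^{o(1)}B$. Elementary steps are counted at the end of the section.

\subsection{Setup of the Analysis}

\paragraph{Partly solved inputs.}
A \defn{box system} on a convex set $U$ consists of a layering $\lambda$ whose height $r$ is a power of two, some of its cells designated as \defn{boxes}, a gauge $F$, and a procedure that answers a query on any convex subset $W$ of a box at cost at most $F(W)$.

An \defn{instance} is a convex set with $O(1)$ box systems $(\lambda_i,r_i,F_i)$. All heights are at most a parameter $\bar r=n^{\Theta(1)}$ that is fixed later. Let $\bw(v)=0$ if $v$ lies in a box, and $\bw(v)=w(v)$ otherwise. The \defn{price} of the instance is the gauge
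\[
\Pi=\sum_ir_i^\gamma F_i .
\]
An instance restricts to any convex subset in the obvious way. The goal is to pay for the boxes no more than their price.

\begin{definition}
$\Solve(x,\xi)$ is the statement that, on every instance $U$ whose intervals have at most $x$ vertices, a query can be answered at cost $\lesssim\xi\bw(U)+\Pi(U)$.

$\Prep(x,K,\xi)$ is the statement that every instance $U$ with $|U|\le x$ can be preprocessed at cost $\lesssim K(\xi\bw(U)+\Pi(U))$ to give
\begin{itemize}
\item a unit gauge $\Gamma$ with $\Gamma(U)\lesssim\xi\bw(U)$, and
\item a procedure that answers a query on any convex $W\subseteq U$ at cost $\lesssim\Gamma(W)+\Pi(W)$.
\end{itemize}
\end{definition}

For $\xi,K\ge1$, the statement $\Solve(x,\xi)$ implies $\Prep(x,K,\xi)$: give each vertex $v$ exactly $\lceil\xi\rceil\bw(v)$ one-vertex chains.

\paragraph{Scales.}
For a power of two $t$, let $\Lambda_t=\sum_i\lfloor t\lambda_i/r_i\rfloor$. This layering has height $O(t)$. Let $C$ be a connected convex set on which $\Lambda_t$, and hence each summand, is constant. If $r_i\le t$, then $\lambda_i$ is constant on $C$, so $C$ either lies inside a box of system $i$ or misses all its boxes. If the former happens for some such $i$, then $C$ is \defn{boxed at scale $t$}. Queries on $W\subseteq C$ then cost at most $r_i^{-\gamma}\Pi(W)$.

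Otherwise we regard $C$ as an instance \defn{at scale $t$}. Drop the systems with $r_i\le t$, and reduce each other $\lambda_i$ modulo its new height $r_i/t$. This leaves $\bw$ unchanged on $C$, and the new price is at most $t^{-\gamma}\Pi$.

\paragraph{Bisection trees.}
Let $\mu$ be a layering of $U$ whose height $h$ is a power of two, and let $s\le h$ be a power of two. The \defn{bisection tree} for $(\mu,s)$ has root $U$. Below the root, its nodes at level $j=0,\dots,\lg h$ are the cells of
\[
\lfloor2^j\mu/h\rfloor+\Lambda_{\min\{2^j,s\}},
\]
taken at scale $\min\{2^j,s\}$. Boxed nodes are not subdivided. The layering of level $j$ has height $O(2^j)$, and the children of any node are the cells of a layering of that node with height $O(1)$. A boxed node lies in a box whose system has height equal to the node's scale, because it was not boxed at a smaller scale.

These trees remove a circularity: preprocessing needs queries, and queries need preprocessing.

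\begin{lemma}\label{lem:boot}
Let $\Psi=c_1\bw+c_2\Pi$ with $c_1\ge0$, $c_2>0$, and let $q\ge1/c_2$. Suppose a construction works as follows on $U$ and on its sub-instances $T$. Given query access to $T$ at cost $O(q\Psi(T))$, it builds at cost $p\Psi(T)$ a procedure for queries on $T$ that costs at most $q\Psi(T)$ and no longer uses the given access. Then the construction can be run on $U$, without any given access, at cost $\Ot(p\Psi(U))$.
\end{lemma}
\begin{proof}
Take the bisection tree in which $\mu$ is the topological numbering and $s=h$. Its leaves are singletons or boxed. Run the construction on the other nodes, level by level from the bottom. Access to a node $T$ is a sweep over its children. A boxed child costs at most its price in the instance $T$. By~\eqref{eq:gauge} the sweep therefore costs $O(q\Psi(T))$. The nodes of level $j$ are disjoint and have total price $O(2^j)2^{-j\gamma}\Pi(U)=O(\Pi(U))$. So each of the $O(\log n)$ levels costs $O(p\Psi(U))$.
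\end{proof}

\subsection{A Cut Pays for Preprocessing}

\begin{lemma}\label{lem:sweep}
Let $t=k^J\le\poly(n)$ with $J\ge1$. Then $\Prep(x,t^\rho,\xi)$ implies $\Solve(x,t^\rho\xi)$. Moreover, $\Solve(\nu_0,\bar r^{\rho})$ holds.
\end{lemma}
\begin{proof}
Let $\Psi_j=\xi\bw+k^{-\rho j}\Pi$. Consider instances $U$ whose intervals have at most $x$ vertices, with $|U|\le x$ when $j=0$. We show by induction on $j$ that one can build, at cost $p_j\Psi_j(U)$, a procedure for queries on $U$ of cost $q_j|U|^\eta\Psi_j(U)$. The hypothesis gives the case $j=0$, with $p_0\lesssim t^\rho$ and $q_0\lesssim1$. We may take $q_0\ge k^\gamma$. For $j\ge1$ we will obtain
\[
q_j=Lk^\rho q_{j-1},\qquad p_j=L\,(p_{j-1}+Z^{\gamma+1}n^\eta q_j),
\]
for some $1\le L=\Ot(1)$ that does not depend on $j$.

By Lemma~\ref{lem:boot}, assume query access to $U$ at cost $O(q_jn^\eta\Psi_j(U))$. Apply Lemma~\ref{lem:gstep} to the weights $\bw$, the gauge $\Pi$, and the sum of $\Lambda_k$ and a padded layering. Each cell $C$ of the resulting cut lies in an interval, so $|C|\le x$. Take the cells at scale $k$, and apply case $j-1$ to those that are not boxed. The new procedure is the sweep along this cut.

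The value of $\Psi_{j-1}$ on the instance $C$ is at most
\[
\psi(C)=\xi\bw(C)+k^{-\rho j-1}\Pi(C).
\]
A query on a boxed cell costs at most $\Pi(C)\le q_{j-1}\psi(C)$, because $q_{j-1}\ge k^{\rho(j-1)+\gamma}=k^{\rho j+1}$. So a query on any cell costs at most $q_{j-1}|C|^\eta\psi(C)$.

The sum of $\psi$ over all cells is $\Ot(\Psi_j(U))$ by~\eqref{eq:gauge}. Together with the $\Ot(Z)$ queries that build the cut, this gives the bound on $p_j$. The sum of $\psi$ over an antichain of large cells is $\Ot(\Psi_j(U)/k)$. Every other queried cell has $|C|^\eta\le|U|^\eta/k$. The sweep has $\Ot(k)$ stages, so it costs $\Ot(k^{\gamma-1})q_{j-1}|U|^\eta\Psi_j(U)$. This gives the bound on $q_j$.

It follows that $p_J,q_J\lesssim t^\rho$. Building the procedure and using it once costs $\lesssim t^\rho\Psi_J(U)=t^\rho\xi\bw(U)+\Pi(U)$.

For the second claim take $x=\nu_0$, $\xi=1$, and $\bar r\le t\le k\bar r$. The instances that arise at $j=0$ then have no box systems left and at most $\nu_0$ vertices. A single call answers their queries, so no hypothesis is needed.
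\end{proof}

\subsection{Hubs Shrink the Query}

\begin{lemma}\label{lem:hub}
Let $1\le s\le K\le\sqrt{\bar r}$, $x\ge Ks$, and $\xi\ge1$. Then
\[
\Solve(x/K,\ s\xi)\quad\text{and}\quad\Prep(x/(Ks),\ Ks^\rho,\ \xi/s^\rho)\quad\text{together imply}\quad\Prep(x,K,\xi).
\]
\end{lemma}
\begin{proof}
Put $x'=x/K$ and $x''=\lfloor x'/s\rfloor$. Then round $s$ up to a power $k^J$ with $J\ge1$, which affects no estimate up to $\lesssim$. By Lemma~\ref{lem:boot}, assume that preprocessing has query access to $U$ at cost $\lesssim\xi\bw(U)+\Pi(U)$.

\medskip\noindent\emph{Preprocessing.}
\begin{enumerate}
\item Make each vertex of $U$ a \defn{hub} with probability $\min\{1,\Theta(\log n)/x'\}$. With high probability, every interval of $U$ with more than $x'$ vertices contains a hub. Independently draw a test family on $U$ with threshold $x'$. Find the ancestors and descendants in $U$ of each hub and of each member of a test set.
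\item Compute the cut of Theorem~\ref{thm:cut} for $\bw$ and $J$. It has height $\lesssim s$ and width $\lesssim\bw(U)/s$. Let $\mu$ be its layering plus $\Lambda_s$, and call the cells of $\mu$ \defn{regions}. Take the height $h$ of $\mu$ to be a power of two with $s\le h\lesssim s$. Regions are taken at scale $s$.
\item Compute a padded layering of each unboxed region, and call its cells \defn{pieces}.
\item For each piece $D$, let $p(D)\ge1$ be the least power of two that is at least $|D|/x''$. Split $D$ in topological order into at most $p(D)$ runs of at most $x''$ vertices. The run index plus $\Lambda_{sp(D)}$ is, after a shift, a layering of $D$ with height $O(p(D))$. Its cells are \defn{blocks}, taken at scale $sp(D)$. Preprocess each unboxed block $B$ by the second hypothesis, obtaining a gauge $\Gamma_B$.
\end{enumerate}
Steps 1--3 use $\lesssim K+s\lesssim K$ queries in $n^{o(1)}$ stages. The blocks of a piece $D$ have total price $O(p(D))(sp(D))^{-\gamma}\Pi(D)=O(s^{-\gamma}\Pi(D))$. By~\eqref{eq:gauge}, all blocks together have price $\lesssim s^{-\rho}\Pi(U)$. So Step~4 costs
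\[
\lesssim Ks^\rho\bigl(\xi s^{-\rho}\bw(U)+s^{-\rho}\Pi(U)\bigr),
\]
and preprocessing meets its bound.

\medskip\noindent\emph{The gauge.}
Let $\Gamma_B$ be empty if $B$ is boxed or a singleton. Use Lemma~\ref{lem:merge} twice on the cut of Step~2. Merging the chains of all $\Gamma_B$ gives a unit gauge $\Gamma'$. Merging $\bw(v)$ one-vertex chains for each $v$ in a non-singleton cell gives a unit gauge $\Gamma''$. They satisfy
\[
\Gamma'(U)\lesssim\xi s^{-\gamma}\bw(U),\qquad\Gamma''(U)\lesssim\bw(U)/s.
\]
Output $\Gamma=\lceil s^\gamma\rceil\Gamma'+\lceil s\xi\rceil\Gamma''$, where the multiples are formed by repeating chains. Then $\Gamma(U)\lesssim\xi\bw(U)$. Two facts will be used.

First, let $F=\Gamma'+s^{-\gamma}\Pi$. A query on a convex subset $W$ of a block $B$ costs $\lesssim F(W)$. For an unboxed block this holds because distinct chains of $\Gamma_B$ remain distinct in $\Gamma'$. A boxed block lies in an unboxed region, so its box belongs to a system of height more than $s$.

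Second, let $X\subseteq U$ be convex. Call a region \defn{full} if it is contained in $X$, and call a vertex of $X$ \defn{exposed} if its region is not full. Then
\begin{equation}\label{eq:exp}
\bw(\text{exposed vertices})\le2\Gamma''(X).
\end{equation}
Indeed, an exposed vertex $v$ lies on $\bw(v)$ chains of $\Gamma''$. If such a chain has vertices $u,v,y\in X$ in this order, then the whole cut cell of $v$ lies in $[u,y]\subseteq X$. So only the first and last vertices of a chain in $X$ can be exposed.

\medskip\noindent\emph{Answering a query.}
Let $S\subseteq W$ be the sources. Step~1 tells us the set $H_1$ of hubs reached from $S$ and the set $H_0$ of the other hubs. All of $R^+(H_1)$ is reached, and none of $R^-(H_0)$ is. The remainder
\[
X_0=W\setminus\bigl(R^+(H_1)\cup R^-(H_0)\bigr)
\]
is convex and has no hub, so its intervals have at most $x'$ vertices. A source that reaches $X_0$ lies in $X_0$. It remains to answer the query on $X_0$ with sources $S\cap X_0$.

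Apply Lemma~\ref{lem:sig} to $X_0$ with the stored test family; this needs no new queries. The tests affect neither the answers of this procedure nor the gauge $\Gamma$. Hence the queries posed to it, and so the sets $X_0$, are independent of the tests. Sweep the resulting $\Ot(1)$ layers. By part~(i) of the lemma, each cell $X$ has $d_X^-\le x'$ throughout or $d_X^+\le x'$ throughout. (If both $a$ and $b$ exist, then $|X|\le x'$.) By symmetry assume that $d_X^-\le x'$. By~\eqref{eq:gauge} it suffices to answer a query on $X$ at cost $\lesssim\Gamma(X)+\Pi(X)$.

Take the bisection tree of $X$ for $(\mu,s)$. Its layerings are constant on regions, so no full region is ever split. Working from the bottom, divide each unboxed node $T$ below the root into \defn{clusters}.
\begin{itemize}
\item At the last level, $T$ is a component of the intersection of $X$ with a region. If that region is full, the clusters are its pieces. Otherwise $T$ is a single cluster.
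\item At any other level, the clusters are the cells of a padded layering of $T$. The $\Ot(1)$ queries needed to find it are sweeps over the children of $T$.
\end{itemize}
From then on, a query on $T$ is a sweep over its clusters. The query on $X$ goes to the nodes of level~$0$. In total, each cluster and each boxed node receives $\Ot(1)$ queries, each with share at least $1/\Ot(1)$. So it suffices to bound the cost of one query in every cluster and boxed node of a fixed level $j$.

\medskip\noindent\emph{Querying a cluster.}
A cluster $Q\subseteq T$ is an instance at the scale of $T$. If it meets a full unboxed region, we give it one more box system. Start with $\mu$, which takes at most $h/2^j$ values on $Q$. Inside full unboxed regions, refine it lexicographically by the layering into pieces and then by the layering into blocks. The cells inside these regions are the new boxes. Each lies in a block, so $F$ times a factor $n^{o(1)}$ is a valid gauge for them.

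Full boxed regions are already covered by old boxes. So every vertex of $Q$ that now lies in no box is exposed. The intervals of $Q$ have at most $x'$ vertices, and we answer the query by $\Solve(x',s\xi)$.

To bound the height $r_Q$ of the new system, consider the pieces of full unboxed regions that meet $Q$ in the layer $\mu=i$. Let $D_i$ be a largest one, if there is any. Then
\[
r_Q\lesssim h/2^j+\sum_i|D_i|/x''.
\]
By~\eqref{eq:pad}, a vertex of $D_i\cap Q$ has at least $|D_i|/2$ ancestors in its region. That region is full, so these ancestors lie in $T$. They precede the upper anchor $b$ of $Q$, and they are distinct for distinct $i$. Using~\eqref{eq:pad} again, $\sum_i|D_i|\le2d_T^-(b)\le4d_T^-(v)$ for every $v\in Q$. Thus
\[
r_Q\lesssim h/2^j+d_T^-(v)/x''\qquad\text{for every }v\in Q.
\]
In particular $r_Q\lesssim s$, so $r_Q\le\bar r$. Put $r_Q=0$ if no system was added.

Now fix a chain in $X$. It meets $O(2^j)$ nodes of level $j$, and $\Ot(1)$ clusters in each. Let $v_T$ be its last vertex in the node $T$. The ancestors counted by the numbers $d_T^-(v_T)$ are distinct, and all precede the last vertex of the chain. So $\sum_Td_T^-(v_T)\le x'$. The sum of $r_Q$ over the clusters that meet the chain is therefore $\lesssim h+x'/x''\lesssim s$, and the sum of $r_Q^\gamma$ is $\lesssim s^\gamma$. Summing over the chains of $F$, the new systems of level $j$ have total price
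\[
\lesssim s^\gamma F(X)\le\Gamma(X)+\Pi(X).
\]
The old systems and the boxed nodes contribute $\lesssim2^j\min\{2^j,s\}^{-\gamma}\Pi(X)\lesssim\Pi(X)$, since $2^j\le h\lesssim s$. By~\eqref{eq:exp}, the vertices outside boxes contribute $\lesssim s\xi\,\Gamma''(X)\le\Gamma(X)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:red}}

Lemma~\ref{lem:hub} is applied repeatedly to its own second hypothesis. The following inequality shows that this process stops.

\begin{lemma}\label{lem:ineq}
For $0<g<1$ we have $\rho g(1-g)/(1+\gamma g)\le\tau(\gamma)$.
\end{lemma}
\begin{proof}
The bounds $\rho$ and $1$ are clear. Put $\beta=1/\gamma$ and $y=(\beta+g)/2$. By the inequality of arithmetic and geometric means, the left side divided by $\gamma$ is
\[
\frac{\beta g\,(1-\beta)(1-g)}{\beta+g}\le\frac{y^2(1-y)^2}{2y}=\frac{y(1-y)^2}{2}\le\frac2{27}.\qedhere
\]
\end{proof}

\paragraph{Parameters.}
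Let $\tau=\tau(\gamma)+\epsilon/2$. Starting from $\kappa_0=1$ and $b_0=0$, define
\[
\sigma_j=(1-\tau)\kappa_j-\tau b_j,\qquad\kappa_{j+1}=\kappa_j+\rho\sigma_j,\qquad b_{j+1}=b_j+\kappa_j+\sigma_j,
\]
and stop at the first index $\ell$ with $\sigma_\ell\le0$. For $j<\ell$ the ratio $g_j=\sigma_j/\kappa_j$ lies in $(0,1)$. Substituting and applying Lemma~\ref{lem:ineq},
\[
g_{j+1}-g_j=\frac{\rho g_j(1-g_j)-\tau(1+\gamma g_j)}{1+\rho g_j}\le-\frac\epsilon2.
\]
So $\ell\le2/\epsilon+1$.

For a small constant $\zeta>0$, let $t$ be the least power of $k$ with $t\ge Y^\zeta$. Put
\[
K=t^\rho,\qquad M=K^{b_\ell+\kappa_\ell},\qquad\bar r=M^2,\qquad f(x)=M^{2\rho+\tau+1}(x/\nu_0)^\tau.
\]
Choose $\zeta$, depending only on $\gamma$ and $\epsilon$, so that $t\le Y$ and $M^{2\rho+\tau+1}\le Y^{\epsilon/3}$.

\paragraph{Cost.}
We prove $\Solve(x,f(x))$ for $\nu_0/M\le x\le\nu$ by induction on $\lceil\log_K(x/\nu_0)\rceil$. If $x\le\nu_0$, then $f(x)\ge\bar r^\rho$, and the second claim of Lemma~\ref{lem:sweep} applies.

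Let $x>\nu_0$. For $0\le j\le\ell$ set
\[
x_j=x/K^{b_j},\qquad K_j=K^{\kappa_j},\qquad s_j=K^{\max\{\sigma_j,0\}},\qquad\xi_j=f(x)/K_j.
\]
Then $1\le s_j\le K_j\le M$, $\xi_j\ge1$, and $x_j/(K_js_j)\ge\nu_0/M\ge1$. Also $x_j/K_j\le x/K$ and
\[
f(x_j/K_j)=\xi_jK^{\sigma_j}\le s_j\xi_j.
\]
So the inductive hypothesis gives $\Solve(x_j/K_j,s_j\xi_j)$.

Lemma~\ref{lem:hub} now yields $\Prep(x_j,K_j,\xi_j)$ for $j=\ell,\ell-1,\dots,0$. For $j=\ell$ we have $s_j=1$, so its second hypothesis follows from its first. For $j<\ell$ its second hypothesis is exactly $\Prep(x_{j+1},K_{j+1},\xi_{j+1})$. The case $j=0$ is $\Prep(x,t^\rho,f(x)/t^\rho)$, which Lemma~\ref{lem:sweep} turns into $\Solve(x,f(x))$.

The depth of this induction is bounded in terms of $\gamma$ and $\epsilon$. So instances have $O(1)$ box systems, and the hidden factors multiply to $n^{o(1)}$. On an instance with no box systems, the cost is $\lesssim f(\nu)w(U)$, which is at most $Y^{\tau(\gamma)+\epsilon}w(U)$ even with the hidden factor.

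\paragraph{Elementary steps and shares.}
The parameters $t,K_j,s_j,\xi_j,\bar r$ are all $Y^{O(1)}$. Each construction in Lemmas~\ref{lem:sweep} and~\ref{lem:hub} has $Y^{O(1)}$ stages, and it involves each vertex and arc in $Y^{O(1)}$ elementary steps and subroutine invocations. Here the subroutines are the procedures of its hypotheses and of its box systems. New box systems use only procedures from earlier in the induction, so invocations nest to constant depth.

Each vertex $v$ lies on $Y^{O(1)}w(v)$ chains. In each preprocessed set it stores $Y^{O(1)}$ further items: its relations to the hubs and test vertices, its layer numbers, and the sizes of its region and piece. A query on a subset $W$ reads this data only at vertices of $W$. So the elementary steps have work $Y^{O(1)}\|U\|$ and span $Y^{O(1)}$, and all shares are at least $Y^{-O(1)}$. Since $n^{o(1)}\le Y$, these exponents depend only on $\gamma$ and $\epsilon$. This proves Theorem~\ref{thm:red}.\qed

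\section{Balancing Work and Span}\label{sec:bal}

Let $\alpha=2/27$. Fix an integer $1\le\bar d\le n$, which will be the average degree, and use the weights $w(v)=\bar d+\deg(v)$. This section proves the following.

\begin{theorem}\label{thm:almost}
For every constant $\epsilon>0$, a query on a convex set $U$ can be answered with high probability using $O(n^\epsilon w(U))$ work and $O((n/\bar d)^\alpha n^\epsilon)$ span.
\end{theorem}

In the proofs below, $\epsilon$ is small and bounds with $n^{O(\epsilon)}$ in place of $n^\epsilon$ suffice. Theorem~\ref{thm:red} is applied recursively to its own calls, for $O(1/\delta)$ levels. The \defn{total share} $\Theta$ of a call is the product of the shares on its path in the recursion. Along any chain of dependencies, the total shares of the calls at one level sum to at most $1$. So if every call has $\Theta\ge\Theta_0$, such a chain passes through at most $1/\Theta_0$ calls per level.

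A large fixed $\gamma$ handles the bottom of the recursion.

\begin{lemma}\label{lem:dense}
For every constant $\epsilon>0$, a query on $U$ can be answered with high probability using $O(n^\epsilon|U|^2)$ work and $O(n^\epsilon)$ span.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:red} with unit weights, $\gamma=1/\epsilon$, and $\delta=\epsilon/c$. Calls $W$ at level $i$ have at most $|U|/Y^i$ vertices. Once this bound is below $Y^2$, use BFS. At level $i$,
\[
\sum_W|W|\,\Theta^{-\gamma}\le|U|\,Y^{(1+\epsilon)i}\le n^3.
\]
Hence every nonempty call has $\Theta\ge n^{-3\epsilon}$, and $\sum_W|W|^2\le n^\epsilon|U|^2$. A call has at most $|W|^2$ arcs, and $Y^c=n^\epsilon$.
\end{proof}

A small $\gamma$ favors work and a large $\gamma$ favors span. The main recursion lets each call choose $\gamma$ according to how much of its time it has used.

\begin{proof}[Proof of Theorem~\ref{thm:almost}]
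First we make Theorem~\ref{thm:red} uniform over $\gamma\in[0,3/\epsilon]$. Shares are at least $Y^{-c}$, so the procedure for $\gamma_0>1$ has cost at most $Y^{\alpha\gamma+2\epsilon}w(U)$ with respect to every $\gamma$ within $\epsilon/(c+1)$ of $\gamma_0$. The procedure for $1+\epsilon$ has cost at most $Y^{2\epsilon}w(U)$ with respect to every $\gamma\le1+\epsilon$. By compactness, finitely many procedures cover the whole range. Let $c$ be the largest of their constants, and let $\delta=\epsilon^3/c^2$.

Calls at level $i$ have at most $n/Y^i$ vertices. Once this bound is below $\max\{\bar d,Y^2\}$, use Lemma~\ref{lem:dense}. Otherwise define the \defn{lag} $z$ of the call and a potential $\phi$ by
\[
z=\log_Y(1/\Theta)-\alpha i,\qquad\phi(z)=\frac{\delta}{2\epsilon^2}\max\{z,0\}^2,
\]
and use the procedure for $\gamma=\phi'(z)$. We claim that at level $i$,
\begin{equation}\label{eq:pot}
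\sum_Ww(W)\,Y^{\phi(z)}\le Y^{3\epsilon i}w(U).
\end{equation}
This holds for $i=0$. Suppose it holds for $i$. The right side is at most $2n^{2+3\epsilon}\le n^3$, so every nonempty call has $\phi(z)\le3/\delta$. Hence $z\le3\epsilon/\delta$ and $\gamma\le3/\epsilon$, so the required procedure exists.

A child $W'$ of $W$ with share $\theta$ has lag $z+\Delta$, where $\Delta=\log_Y(1/\theta)-\alpha$ and $|\Delta|\le c$. The cost bound reads $\sum_{W'}w(W')Y^{\gamma\Delta}\le Y^{2\epsilon}w(W)$. Moreover
\[
\phi(z+\Delta)\le\phi(z)+\gamma\Delta+\frac{\delta c^2}{2\epsilon^2}\le\phi(z)+\gamma\Delta+\epsilon.
\]
Together these give~\eqref{eq:pot} for $i+1$.

By~\eqref{eq:pot}, each level has total weight at most $n^{3\epsilon}w(U)$. A call at the last level has $|W|^2\le Y^2\bar d\,|W|\le Y^2w(W)$. Since $Y^c\le n^\epsilon$, the work is $n^{O(\epsilon)}w(U)$. Every call has $Y^i\le Yn/\bar d$, and so
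\[
1/\Theta=Y^{\alpha i+z}\le(Yn/\bar d)^\alpha n^{3\epsilon}.
\]
This gives span $(n/\bar d)^\alpha n^{O(\epsilon)}$.
\end{proof}

\section{Nearly Linear Work}\label{sec:lin}

A cut lets us apply Theorem~\ref{thm:almost} to only a polynomially small fraction of the graph. This removes the factor $n^\epsilon$ from the work.

\begin{theorem}\label{thm:dag}
For every constant $\epsilon>0$, a query on a convex set $U$ can be answered with high probability using $\Ot(w(U))$ work and $O((n/\bar d)^\alpha n^\epsilon)$ span.
\end{theorem}
\begin{proof}
Let $\ell=\lceil1/\epsilon\rceil$ and $s_i=n^{\epsilon/8^i}$. Define $\epsilon'$ by $n^{\epsilon'}=s_\ell^{1/4}$, and let $\mathcal A$ be the algorithm of Theorem~\ref{thm:almost} for $\epsilon'$. Now use Theorem~\ref{thm:cut} with polylogarithmic parameters: $k$ is the least power of two with $k\ge L^4$, and $Z=k^{\lceil1/\epsilon'\rceil}$. Then $n^\eta\le s_\ell^{1/4}$. With $J=\lceil\log_ks_i\rceil$, the cut of a set $T$ has height at most $s_i^2$ and width at most $w(T)/\sqrt{s_i}$.

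Arrange $U$ in a tree of segments of the topological order, with at most $\lceil n^\epsilon\rceil$ children per segment. Level $0$ consists of singletons and level $\ell$ is $U$. For $i=1,\dots,\ell$ in turn, compute the cut with parameter $s_i$ for every segment $T$ of level $i$.

To answer a query on a convex $W\subseteq T$ during this computation, visit the children of $T$ that meet $W$ in order. Sweep each along its cut, restricted to $W$, and use $\mathcal A$ on the queried cells. The sweep descends recursively through the $O(\log n)$ levels of the cut and visits only cells that meet $W$. As $k$ and $Z$ are polylogarithmic, its work outside $\mathcal A$ is $\Ot(w(W))$. The queried cells form an antichain in each child. So the work inside $\mathcal A$ is $O(s_\ell^{1/4}w(T)/\sqrt{s_{i-1}})$, or zero if $i=1$.

A batch consists of at most $s_i^2=s_{i-1}^{1/4}$ queries on disjoint sets, so its work is $\Ot(w(T))$. There are $\Ot(1)$ batches per segment and $O(1)$ levels. Finally, answer the given query by sweeping the cut of $U$, which also takes $\Ot(w(U))$ work. The total span is $\Ot(n^\epsilon s_1^2)$ times the span of $\mathcal A$.
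\end{proof}

\section{General Digraphs}\label{sec:gen}

This section completes the proof of Theorem~\ref{thm:main}. Given an ordering of the vertices of a digraph, call each arc \defn{forward} or \defn{backward} accordingly. The forward arcs form a DAG with a known topological order.

\begin{lemma}\label{lem:halve}
Given an ordered digraph, one can compute with high probability an ordered partition of its vertices in which every part lies inside a strongly connected component. The expected number of arcs that go from a later part to an earlier one is at most half the number of backward arcs. The computation takes $\Ot(1)$ elementary steps and $\Ot(1)$ rounds of queries, each round on vertex-disjoint subgraphs of the forward DAG.
\end{lemma}
\begin{proof}
Give forward arcs length $0$ and backward arcs length $1$. Let $I=\Theta(\log n)$ and $B=\lceil4I(1+\ln n)\rceil$. Start with a single unfinished part. In iteration $i=1,\dots,I$, do the following in each unfinished part $C$, measuring distances in the subgraph induced by $C$.

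Choose a random ranking $\pi$ of $C$ and a uniformly random integer radius $r$ with $(I-i)B\le r<(I-i+1)B$. Write $u\to v$ if $\dist(u,v)\le r$. Let
\[
\pi^-(v)=\min\{\pi(u):u\to v\},\qquad\pi^+(v)=\min\{\pi(u):v\to u\}.
\]
Split $C$ according to the pair $(\pi^-,\pi^+)$. Order the new parts by decreasing $\pi^-$, and then by increasing $\pi^+$. A part with $\pi^-=\pi^+$ lies in the strongly connected component of the vertex of that rank, and is finished.

\emph{Implementation.} In a labeled DAG, the least label among the ancestors of each vertex can be found in $O(\log n)$ rounds. Query from the vertices whose labels lie in the lower half of the range. Then recurse on the reached set with the lower half, and on the remaining set with the upper half. Alternating $r+1$ such computations with one relaxation of the backward arcs gives $\pi^-$. The values $\pi^+$ are symmetric.

\emph{Backward arcs.} An arc $(u,v)$ inside $C$ is turned backward only if $\pi^-(u)<\pi^-(v)$ or $\pi^+(v)<\pi^+(u)$. Neither can happen to an arc of length $0$. For an arc of length $1$, the first event requires the vertex that attains $\pi^-(u)$ to be at distance exactly $r$ from $u$. For the $j$th closest vertex this has probability at most $1/(Bj)$. The second event is symmetric. Over all iterations the probability is at most $2I(1+\ln n)/B\le1/2$.

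\emph{Termination.} Fix $v\in C$ and $r$. Let $N=\{u:u\to v\text{ or }v\to u\}$. Let $A\subseteq N$ consist of the vertices with only $u\to v$, and $D\subseteq N$ of those with only $v\to u$. The vertex $u$ of least rank in $N$ is uniformly distributed. If $u\notin A\cup D$, then $v$ is finished, and we count all of $N$ as removed.

If $u\in A$, then $\pi^-(v)=\pi(u)<\pi^+(v)$. So every $y$ in the new part of $v$ has $u\to y$ and $y\not\to u$. This relation between $u$ and $y$ is antisymmetric, so on average at least half of $A$ is removed from the part of $v$. The case $u\in D$ is symmetric. With $p=(|A|+|D|)/|N|$, the expected fraction of $N$ removed is at least $(1-p)+p^2/4\ge1/4$. Parts and radii only shrink, so the next set $N$ consists of surviving vertices. Since $v\in N$ while $v$ is unfinished, $v$ remains unfinished after $I$ iterations with probability at most $n(3/4)^I$.
\end{proof}

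\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start from any ordering. Apply Lemma~\ref{lem:halve}, contract the parts, discard loops and parallel arcs, and repeat. After $O(\log n)$ repetitions, with high probability no backward arc remains. The contracted vertices are then the strongly connected components in topological order, and one more query finds those reached from the source.

Answer all queries by Theorem~\ref{thm:dag} with $\bar d=\lceil m/n\rceil$ and $\epsilon/2$. There are $\Ot(1)$ rounds, the subgraphs in a round have total weight $O(m)$, and $n/\bar d\le n^2/m$.
\end{proof}

\section{Conclusions}

Nearly linear work is compatible with span $O(n^{2/27+\epsilon})$ on every digraph, and with span $O(n^\epsilon)$ when $m=n^{2-o(1)}$. The natural goal is span $n^{o(1)}$ at every density, and this paper does not reach it. Lemma~\ref{lem:ineq} is tight at $\gamma=3$ and $g=1/3$, so a smaller exponent appears to need a stronger form of Theorem~\ref{thm:cut} or Lemma~\ref{lem:hub}. This is a limit of the analysis and not a lower bound for the problem. Can the searches from the hubs share their work, or be replaced by approximate searches?

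The power of $\log n$ in the work grows quickly as $\epsilon$ decreases, and no attempt was made to reduce it. It would also be interesting to know whether cuts of small width have an analogue for shortest paths.

\end{document}
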